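\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Db}{\mathcal{D}^b}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Se}{\mathsf{S}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\LL}{\mathsf{L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hi}{hi}
\DeclareMathOperator{\lo}{lo}

\title{Symmetries of Phantoms}
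\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension at least two with ample canonical class. Let $\A$ be the orthogonal to an exceptional collection of vector bundles whose helix has no forward morphisms and no infinite chain of extensions. We classify all Fourier--Mukai equivalences between such categories. In particular $\Aut(\A)$ is the stabilizer of the helix in $\Aut\Db(X)$.

For the phantom of a fake projective space this group is $\Z^2\times\Aut(X,\OO(1))$. We also compute it for Burniat surfaces and for some categories with zero Grothendieck group. This answers a question of Sosna for these categories.
\end{abstract}

\maketitle

\section{Introduction.}

Bondal and Orlov \cite{BO} proved that every equivalence $\Db(X)\to\Db(X')$ between smooth projective varieties with ample canonical class is \emph{standard}, that is, of the form
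\[
\Psi=g_*(-)\otimes L[s]
\]
for an isomorphism $g\colon X\to X'$, a line bundle $L$ and an integer $s$. We ask how much of this rigidity survives in a semi-orthogonal component which carries none of the cohomology of $X$.

Following Galkin, Katzarkov, Mellit and Shinder \cite{GKMS}, a non-zero admissible subcategory is an \emph{$H$-phantom} if its Hochschild homology is zero, and a \emph{$K$-phantom} if its Grothendieck group is zero. The first examples were found on the Godeaux, Burniat, Beauville and Barlow surfaces \cite{BBS,AO,GS,BBKS} and on products of surfaces \cite{GO}. It is conjectured in \cite{GKMS} that on a fake projective $n$-space with $\omega_X=\OO(n+1)$ the sequence $\OO,\OO(-1),\dots,\OO(-n)$ is exceptional for a suitable $\OO(1)$, so that its orthogonal is an $H$-phantom. This is proved there for the six fake projective planes whose automorphism group is the non-abelian group $G_{21}$ of order $21$. Further cases are due to Fakhruddin \cite{Fa} and Keum \cite{Ke}.

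Less is known about the phantoms themselves. Kuznetsov \cite{Ku} computed their Hochschild cohomology in low degrees, and showed in several examples that the phantom and the surface have the same formal deformations. Kuznetsov, Liu and Perry \cite{KLP} constructed bounded t-structures on them. Sosna \cite[Question 4]{So} asked whether the autoequivalence group of a phantom can be described, and whether it reflects the geometry of the variety. Mattoo \cite{Ma}, who constructed objects in Krah's phantom \cite{Kr}, pointed out the need for an intrinsic characterization of such objects.

\medskip

Throughout, $X$ is a smooth complex projective variety of dimension $n\ge2$ with ample canonical bundle $\omega$. An exceptional collection of vector bundles $E_1,\dots,E_m$ extends to a \emph{helix} $\hh=\{E_a\}_{a\in\Z}$ by the rule $E_{a+m}=E_a\otimes\omega^{-1}$. We call the collection {\it\bfseries tall} if
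\begin{itemize}
\item[(T1)] $\Hom(E_a,E_b)=0$ for all $a<b$;
\item[(T2)] there is no infinite sequence $a_0<a_1<\cdots$ with $\Ext^1(E_{a_i},E_{a_{i+1}})\neq0$ for all $i$.
\end{itemize}
These are versions, for the whole helix, of the conditions by which Kuznetsov bounds the height of a collection. We give $\hh$ the partial order generated by the relations
\begin{equation}\label{order}
E_a\prec E_b\quad\text{if $b=a+m$, or if $a<b$ and $\RHom(E_a,E_b)\ne0$.}
\end{equation}
A standard equivalence $\Psi$ \emph{respects} helices $\hh$ and $\hh'$ if $g_*(-)\otimes L$ induces an isomorphism of ordered sets $\hh\to\hh'$. Composing it with mutations, we get an equivalence $\Psi_\sharp$ between the orthogonals to the two collections.

An equivalence of admissible subcategories will always mean a $\C$-linear Fourier--Mukai equivalence, considered up to isomorphism of kernels. This is the same as an equivalence of the induced dg enhancements \cite{To}.

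\begin{theorem}\label{main}
Let $\A\subset\Db(X)$ and $\A'\subset\Db(X')$ be the orthogonals to tall collections with helices $\hh$ and $\hh'$. Then $\Psi\mapsto\Psi_\sharp$ is a bijection from the set of standard equivalences $\Db(X)\to\Db(X')$ which respect the helices onto the set of equivalences $\A\to\A'$.

In particular $\Aut(\A)$ is isomorphic to the subgroup of $\Aut\Db(X)$ which respects $\hh$.
\end{theorem}

We do not assume that the dimensions, or the lengths of the collections, are equal. Thus $\A$ determines both the variety and the helix. For the categories of \cite{GKMS} we get the following.

\begin{theorem}\label{fake}
1) Let $X$ be a fake projective space of dimension $n\ge2$ with $\omega=\OO(n+1)$, on which $\OO,\dots,\OO(-n)$ is an exceptional collection. Let $\A_X$ be the orthogonal $H$-phantom. Then
\[
\Aut(\A_X)\cong\Z\times\Z\times\{g\in\Aut(X)\mid g^*\OO(1)\cong\OO(1)\}.
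\]
The first factor is generated by the shift. The second is generated by a functor whose $(n+1)$-st power is the inverse Serre functor shifted by $n$.

2) The $H$-phantoms of the six fake projective planes $S$ with $\Aut(S)=G_{21}$ are pairwise inequivalent. Each has autoequivalence group $\Z^2\times G_{21}$.

3) For these six planes the equivariant phantom $\A_S^G\subset\Db_G(S)$ with $G=\Z/7$ also has autoequivalence group $\Z^2\times G_{21}$.
\end{theorem}

By \cite[Section 3]{GKMS}, four of the categories in 3) are $K$-phantoms.

\medskip

Theorem \ref{main} is proved in Section 2. The outline is the one used by Li, Nuer, Stellari and Zhao \cite{LNSZ} for Enriques surfaces: characterize the projections of the exceptional objects intrinsically, and then glue the exceptional objects back one at a time. On an Enriques surface the projections are spherical objects. Here we recognize them by a different property. For every non-zero $N\in\A$ we compute the lowest degree of $\RHom(N,\Se^{-k}N)$ for $k\gg0$, where $\Se$ is the Serre functor (Proposition \ref{asymp}). We then classify the objects for which this degree is at least $nk+2n-1$ (Proposition \ref{special}). Powers of Serre functors of orthogonals were studied through mutations by Kuznetsov and Perry \cite{KP}.

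In Section 3 we prove Theorem \ref{fake} and treat the Burniat surfaces.

We do not know whether tallness can be dropped. We claim nothing about the phantoms of \cite{BBS,BBKS,Kr}, or about exact equivalences which are not of Fourier--Mukai type. The other problem raised in \cite{GKMS}, the classification of minifolds, is not addressed here.

\section{Tall collections}

All functors are derived. For an exceptional bundle $E$ we write $\LL_EN$ for the cone of $\RHom(E,N)\otimes E\to N$. We refer to \cite{Bo,BK} for mutations and helices. The orthogonal $W^\perp$ to a collection $W$ consists of the objects $N$ with $\RHom(E,N)=0$ for all $E\in W$. It is equivalent, by a mutation, to the orthogonal on the other side.

An object is \emph{built from} some others if it is an iterated extension of them. For a non-zero complex $M$ we let $\hi(M)$ be the largest $p$ with $\cH^p(M)\neq0$, and we put $\lo(M)=-\hi(M^\vee)$. These are the highest and the lowest degrees which occur in the derived fibres of $M$.

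Fix a tall collection with $m\ge1$. Any $m$ consecutive members of its helix form an exceptional collection, and Serre duality gives
\begin{equation}\label{duality}
\RHom(E_b,E_a)\cong\RHom(E_{a+m},E_b)^*[-n].
\end{equation}
Hence for $E,F\in\hh$
\begin{equation}\label{compare}
\RHom(F,E)\ne0\quad\Longrightarrow\quad F\preceq E\ \text{ or }\ E\otimes\omega^{-1}\preceq F.
\end{equation}
In particular incomparable members of $\hh$ are completely orthogonal.

\begin{definition}
A \emph{cut} is a subset $I\subset\hh$ which is closed downwards under $\prec$, contains $E_a$ for $a\ll0$, and does not contain $E_a$ for $a\gg0$. Its \emph{window} is $W(I)=(I\otimes\omega^{-1})\setminus I$. We put $\A_I=W(I)^\perp$.
\end{definition}

A window contains one bundle from each orbit of $\otimes\,\omega$. By \eqref{compare}, an ordering of $W(I)$ is exceptional if and only if it is compatible with $\prec$. The helix of the resulting collection is another enumeration of $\hh$ compatible with $\prec$. Again by \eqref{compare}, the relations \eqref{order} are the same for both enumerations. So \emph{every window is a tall collection, and it generates the same ordered helix.}

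If $E$ is maximal in $I$, then $I\setminus E$ is a cut. Its window is obtained from $W(I)$ by replacing the last object $E\otimes\omega^{-1}$ with a new first object $E$. So $\LL_E\colon\A_I\to\A_{I\setminus E}$ is an equivalence. For cuts $J\subset I$ we define $\mu_{J,I}\colon\A_I\to\A_J$ by removing the elements of $I\setminus J$ one at a time. Two ways of doing this differ by transpositions of adjacent incomparable bundles, and the mutations through such bundles commute. For arbitrary cuts we put
\[
\mu_{J,I}=\mu_{I\cap J,J}^{-1}\circ\mu_{I\cap J,I}.
\]
Then $\mu_{K,J}\circ\mu_{J,I}\cong\mu_{K,I}$.

Let $\A=\A_I$ and $\A'=\A'_{I'}$. If $\Psi$ respects the helices, we set
\[
\Psi_\sharp=\mu_{I',\Psi(I)}\circ\Psi|_{\A}.
\]
Since $\Psi$ conjugates $\LL_E$ to $\LL_{\Psi(E)}$, this construction is compatible with composition. For example, the usual formula for the Serre functor $\Se$ of an admissible subcategory says that
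\[
\T:=(-\otimes\omega^{-1})_\sharp\cong\Se^{-1}[n].
\]

\medskip

We now follow an object through all the categories $\A_a=\langle E_a,\dots,E_{a+m-1}\rangle^\perp$, where $\A_1=\A$. For $N\in\A$ let $N_a\in\A_a$ be its image under $\mu$. There are triangles
\begin{equation}\label{tower}
V_a\otimes E_a\to N_{a+1}\to N_a,\qquad V_a=V_a(N)=\RHom(E_a,N_{a+1}).
\end{equation}
We call this sequence the \emph{tower} of $N$. Note that
\begin{equation}\label{twist}
(\T N)_{a+m}\cong N_a\otimes\omega^{-1}.
\end{equation}
The bundles $E_{-a}^\vee$ also form the helix of a tall collection, and the objects $N_{1-a}^\vee$ form a tower for it. Thus a statement about $a\to-\infty$ has a dual statement about $a\to+\infty$.

\begin{lemma}\label{chain}
Let $F_1,F_2,\dots$ be vector bundles with $\Hom(F_j,F_i)=0$ for $j>i$. Let $M_0\to M_1\to\cdots$ be morphisms in $\Db(X)$ such that $M_{j-1}\to M_j$ has cone $W_j\otimes F_j$, for a graded vector space $W_j$. Denote by $C_j$ the cone of $M_0\to M_j$. Then:

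(1) $\cH^p(C_j)$ has a filtration with quotients $W_i^p\otimes F_i$, $i\le j$.

(2) If the sequence is infinite, then for $j\gg0$ the morphism $M_{j-1}\to M_j$ is locally a split monomorphism.
\end{lemma}

\begin{proof}
In the triangle $W_j[-1]\otimes F_j\to C_{j-1}\to C_j$ the first arrow is zero on cohomology sheaves, by induction and the assumption on the $F_i$. This proves (1).

The kernels of $\cH^*(M_0)\to\cH^*(M_j)$ increase, so they are constant for $j\ge j_0$. Let $j>j_0$, and consider the image of $\cH^*(W_j[-1]\otimes F_j)$ in $\cH^*(M_{j-1})$. It dies in $\cH^*(C_{j-1})$, so it comes from $\cH^*(M_0)$. It also dies in $\cH^*(M_j)$, so it is zero. A morphism from a sum of shifted vector bundles which is zero on cohomology sheaves vanishes on every affine open set. This proves (2).
\end{proof}

Let $N\ne0$. By (T1), Lemma \ref{chain} and duality, there is an $r>0$ such that for $a\le-r$ and $b\ge r$ we have, locally on $X$,
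\begin{equation}\label{split}
N_a\cong N_{-r}\oplus\bigoplus_{a\le i<-r}V_i[1]\otimes E_i,\qquad
N_b\cong N_r\oplus\bigoplus_{r\le i<b}V_i\otimes E_i .
\end{equation}
With $a$ and $b$ in this range, put
\[
\beta=\inf_a\lo(N_a),\qquad\tau=\sup_b\hi(N_b),\qquad w(N)=\sup_{a,b}\hi(N_b\otimes N_a^\vee).
\]
By \eqref{split} these do not depend on $r$.

\begin{lemma}\label{degrees}
The numbers $\beta$ and $\tau$ are finite. Moreover:

(1) $V_i[1]$ lies in degrees $\ge\beta+n-1$ for $i\ll0$, and $V_i$ lies in degrees $\le\tau-n+1$ for $i\gg0$.

(2) $\tau-\beta-n+1\le w(N)\le\tau-\beta$.
\end{lemma}

\begin{proof}
For $i<j$ let $q(i,j)\ge1$ be the lowest degree of $\RHom(E_i,E_j)$. For $i<-r$ let $d_i$ be the lowest degree of $V_i[1]$. The lowest degree of zero is $+\infty$. By Serre duality and Serre vanishing there is an $\ell$ such that
\begin{equation}\label{far}
q(i,j)\ge n\quad\text{whenever } j-i>\ell .
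\end{equation}
Put $\beta_0=\lo(N_{-r})$. For the same reason there is an $r'\ge r$ such that, for $i<-r'$, the lowest degree of $\RHom(E_i,N_{-r})$ is exactly $\beta_0+n$. The object $N_{i+1}$ is built from $N_{-r}$ and the $V_j[1]\otimes E_j$ with $i<j<-r$. Hence
\begin{equation}\label{recursion}
d_i\ge\min\Bigl(\beta_0+n-1,\ \min_{i<j<-r}\bigl(d_j+q(i,j)-1\bigr)\Bigr)\qquad(i<-r').
\end{equation}
So $\beta=\min(\beta_0,\inf d_i)$ is finite.

Suppose that $d_i<\beta+n-1$. Applying \eqref{recursion} repeatedly, we find a sequence $i=i_0<i_1<\dots<i_s$ with $i_s\ge-r'$ and
\[
\sum_t\bigl(q(i_{t-1},i_t)-1\bigr)\le d_i-\beta<n-1.
\]
By \eqref{far} every step has length at most $\ell$. At most $n-2$ steps have $q>1$. There cannot be $m$ consecutive steps with $q=1$: two of the indices would be congruent modulo $m$, and periodic repetition would violate (T2). So $i$ is bounded below. This proves the first half of (1). The second half and the finiteness of $\tau$ follow by duality.

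The upper bound in (2) is clear. By \eqref{split}, the lower bound holds as soon as some $d_j\le\beta+n-1$. Suppose that all $d_j\ge\beta+n$. Then $\beta=\beta_0$, and for $i<-r'$ the non-zero space $\Ext^{\beta+n}(E_i,N_{-r})$ injects into $V_i^{\beta+n}$. Thus $d_i\le\beta+n-1$, a contradiction.
\end{proof}

\begin{proposition}\label{asymp}
For $k\gg0$ the lowest degree of $\RHom(N,\T^kN)$ is $n-w(N)$. Equivalently, the lowest degree of $\RHom(N,\Se^{-k}N)$ is $nk+n-w(N)$.
\end{proposition}

\begin{proof}
Choose $a$ and $b$ at which $w=w(N)$ is attained. Put $B=\lfloor k/2\rfloor m$ and $A=B-km$, so that $A\le a$ and $B\ge b$ for large $k$. By \eqref{twist} and Serre duality
\[
\Ext^{n-p}(N,\T^kN)=\Ext^{n-p}(N_B,N_A\otimes\omega^{-k})\cong H^p(X,\mathcal G)^*,
\]
where $\mathcal G=N_B\otimes N_A^\vee\otimes\omega^{k+1}$. There is a morphism from $\mathcal G$ to $\mathcal G_0=N_b\otimes N_a^\vee\otimes\omega^{k+1}$. As $\omega$ is ample, the top degree of $H^*(X,\mathcal G_0)$ is $w$ for $k\gg0$. So it suffices to show that the fibre of $\mathcal G\to\mathcal G_0$ has no hypercohomology in degrees $>w$.

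This fibre is built from the twists by $\omega^{k+1}$ of the objects
\[
V_i\otimes E_i\otimes N_a^\vee,\qquad N_b\otimes(V_j[1]\otimes E_j)^\vee,\qquad V_i\otimes E_i\otimes(V_j[1]\otimes E_j)^\vee,
\]
with $b\le i<B$ and $A\le j<a$. By \eqref{split} each of them is locally a summand of $\mathcal G$, so its cohomology sheaves lie in degrees $\le w$.

For the first two kinds, the cohomology sheaves are sums of sheaves $\mathcal F\otimes\omega^s$, where $\mathcal F$ belongs to a finite list independent of $k$ and $s\ge k/2-1$. Serre vanishing settles these.

For the third kind, $H^*(X,E_i\otimes E_j^\vee\otimes\omega^{k+1})$ is Serre dual to $\RHom(E_i,E_{j+km})$, and $i<B\le j+km$. By (T1) it lies in degrees $\le n-1$. By \eqref{far} it lies in degree $0$ unless $j+km-i\le\ell$. In the remaining case $i\ge B-\ell$ and $j\le A+\ell$. So Lemma \ref{degrees} applies for large $k$, and bounds the degree of the hypercohomology by
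\[
(\tau-n+1)-(\beta+n-1)+(n-1)\le w.\qedhere
\]
\end{proof}

Thus $n$ and the function $w$ are invariants of the category $\A$. The proposition also holds for the empty collection, with $w(N)=\hi(N\otimes N^\vee)\ge0$, directly by Serre duality and ampleness.

\begin{definition}
An object $N\in\A$ is \emph{special} if $\Hom(N,N)=\C$ and $w(N)\le1-n$.
\end{definition}

Equivalences preserve special objects, and $\Db(X)$ itself has none. For $c\in\Z$ define $Z^c\in\A$ by
\[
(Z^c)_{c+1}=\LL_{E_{c+1}}\cdots\LL_{E_{c+m}}E_c .
\]
This is the image of $E_c$ under the left adjoint to the embedding of $\A_{c+1}$. Therefore
\begin{equation}\label{represent}
\RHom(Z^c,N)=V_c(N),\qquad \T Z^c\cong Z^{c+m}.
\end{equation}

\begin{proposition}\label{special}
The special objects of $\A$ are precisely the shifts of the objects $Z^c$.
\end{proposition}

\begin{proof}
For a given $c$ we write $e=c+m$. By \eqref{duality} we have $\RHom(E_e,E_c)=\C[-n]$. So $Y=\LL_{E_e}E_c$ sits in a non-split triangle
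\begin{equation}\label{Y}
E_c\to Y\to E_e[1-n].
\end{equation}

\emph{Step 1: $Z=Z^c$ is special.} The mutations through $E_{e-1},\dots,E_{c+1}$ fix $E_c$, and the mutation through $E_c$ kills it. By (T1) and descending induction on $a$, the object $P_a=\LL_{E_a}\cdots\LL_{E_{e-1}}E_e[1-n]$ is built from objects $E_i[-p]$ with $i\ge a$ and $p\ge n-1$. There is a triangle $E_c\to Z_{c+1}\to P_{c+1}$, whence $\Hom(Z,Z)=\Hom(E_c,Z_{c+1})=\C$. For $a\le c$ we have $Z_a=P_a$, whence $\lo(Z_a)\ge n-1$.

Next put $Q_{c+1}=E_c$, and let $Q_{i+1}$ be the fibre of $Q_i\to\RHom(Q_i,E_i)^*\otimes E_i$. By (T1) and induction, $Q_b$ is built from objects $E_i[p]$ with $i<b$ and $p\ge0$. The object $Q_{e+1}$ lies in ${}^\perp\langle E_{c+1},\dots,E_e\rangle=\A_{e+1}$, and the cone of $Q_{e+1}\to E_c$ lies in $\langle E_{c+1},\dots,E_e\rangle$. So $Z_b=Q_b$ for $b>e$, and $\hi(Z_b)\le0$. Hence $w(Z)\le1-n$.

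\emph{Step 2: the tower of a special object $N$.} Let $a\le-r$ and $b\ge r$. At each point of $X$, every degree in the derived fibre of $N_a$ exceeds every degree in that of $N_b$ by at least $n-1\ge1$. So $N_b\to N_a$ is zero on all derived fibres. By Lemma \ref{chain}(1) its cone has locally free cohomology. By upper semicontinuity, the graded dimensions of the fibres of $N_a$ and of $N_b$ are then constant on $X$. Hence $\hi(N_b)+n-1\le\lo(N_a)$. After a shift of $N$ we may assume that
\begin{equation}\label{gap}
\hi(N_b)\le0\ \text{ for } b\gg0,\qquad\lo(N_a)\ge n-1\ \text{ for }a\ll0 .
\end{equation}
Lemma \ref{chain}(1), applied to the cone of $N_b\to N_a$, now shows that
\begin{equation}\label{Vgap}
V_i^p=0\quad\text{for all $i$ and }1\le p\le n-1 .
\end{equation}
It also shows that $V_i^{\le0}\ne0$ for some $i$, since $N_b\neq0$. By \eqref{split} and \eqref{gap} we have $V_i^{\le0}=0$ for $i\ll0$. Let $c$ be the smallest index with $V_c^{\le0}\ne0$. By \eqref{tower}, the complex $N_c$ has cohomology only in degrees $\ge n-1$. So the canonical truncation of $N_{c+1}$ gives a triangle
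\[
V_c^{\le0}\otimes E_c\to N_{c+1}\to N^+,
\]
where $N^+$ has cohomology only in degrees $\ge n-1$.

Choose a non-zero $u\colon E_c\to N_{c+1}[p]$ with $p\le0$. Since $\RHom(E_e,N_{c+1})=0$, it extends uniquely to $\tilde u\colon Y\to N_{c+1}[p]$. If the composite $Y\to N^+[p]$ were zero, then $\tilde u$ would lift to $V_c^{\le0}[p]\otimes E_c$. The lift would be non-zero on $E_c$, and would split \eqref{Y}. So the composite is non-zero. As $\hi(Y)=n-1$, we conclude that $p=0$ and that
\[
\cH^{n-1}(\tilde u)\colon E_e\to\cH^{n-1}(N_{c+1})
\]
is non-zero.

\emph{Step 3: the morphism $u\colon Z^c\to N$ is split.} Let $M\in\A$ be any object satisfying \eqref{gap}, and put $\mathcal F_i=\cH^{n-1}(M_i)$. Then $\mathcal F_i=0$ for $i\gg0$, and by \eqref{Vgap} there are exact sequences
\[
0\to\mathcal F_{i+1}\to\mathcal F_i\to V_i^n(M)\otimes E_i .
\]
We have $\Hom(E_e,E_i)=0$ for $c<i<e$ by semi-orthogonality, and for $i>e$ by (T1). Hence $\Hom(E_e,\mathcal F_{c+1})=\Hom(E_e,\mathcal F_e)$ embeds in $V_e^n(M)$. In this way $v\mapsto\cH^{n-1}(\tilde v)$ defines a map
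\[
\theta_M\colon\Hom(Z^c,M)=V_c^0(M)\to V_e^n(M),
\]
which is natural in $M$.

Both $Z^c$ and $N$ satisfy \eqref{gap}. By Step 2 we have $u_*\theta_{Z^c}(\mathrm{id})=\theta_N(u)\ne0$. So $u_*\colon V_e^n(Z^c)\to V_e^n(N)$ is non-zero. By \eqref{represent} there are natural isomorphisms
\[
V_e^n(M)=\Hom(\Se^{-1}Z^c,M)\cong\Hom(M,Z^c)^* .
\]
Therefore $u^*\colon\Hom(N,Z^c)\to\Hom(Z^c,Z^c)=\C$ is non-zero, and $u$ is a split monomorphism. As $\Hom(N,N)=\C$, it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Surjectivity.} Let $\Phi\colon\A\to\A'$ be an equivalence. By Proposition \ref{asymp} the two varieties have the same dimension. We argue by induction on $m$. If one collection is empty, then so is the other, by Proposition \ref{special}. In that case the claim is the theorem of Bondal and Orlov.

Let $m\ge1$. By Proposition \ref{special} we have $\Phi(Z^1)\cong Z'^{\,c}[t]$ for some $c$ and $t$. We compose $\Phi$ with a functor $\mu$ and shift the enumeration of $\hh'$, so that $c=1$. Let $I=\{E_a\mid a\le0\}$ and $I'=\{E'_a\mid a\le0\}$. Put
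\[
\bar\A=\langle E_2,\dots,E_m\rangle^\perp=\langle\A,E_1\rangle,
\]
and define $\bar\A'$ in the same way. For $N\in\A$, the triangle \eqref{tower} and the equality $\RHom(N_2,E_1)=0$ give
\[
\RHom(N,E_1)\cong V_1(N)^*[-1]\cong\RHom(N,\Se Z^1[-1]).
\]
So $\bar\A$ is the gluing of $\A$ and $\Db(\C)$ along the module represented by $\Se Z^1[-1]$, and similarly for $\bar\A'$. A gluing is determined by its two components and the gluing bimodule \cite[Section 4]{KL}; compare \cite[Section 2]{LNSZ}. Hence $\Phi$ extends to an equivalence
\[
\bar\Phi\colon\bar\A\to\bar\A'\quad\text{with}\quad\bar\Phi(E_1)\cong E_1'[t].
\]

The collections with $E_1$ and $E_1'$ removed are tall. Let $\bar\hh$ and $\bar\hh'$ be their ordered helices. By induction $\bar\Phi=\Psi_\sharp$ for a standard $\Psi$ which respects $\bar\hh$ and $\bar\hh'$. Transporting the first collection by $\Psi$, we may assume that $X=X'$, that $\Psi$ is the identity, and that $\bar\hh=\bar\hh'$ as ordered sets. We must show that $\hh=\hh'$ as ordered sets, and that $\Phi\cong\mu_{I',I}$.

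Consider the cuts $J=I\cap\bar\hh$ and $J'=I'\cap\bar\hh$ of $\bar\hh$. Put $U=J\setminus J'$ and $U'=J'\setminus J$. Then $\bar\Phi=\lambda'^{-1}\lambda$, where $\lambda$ and $\lambda'$ are the composites of the mutations through the members of $U$ and of $U'$. Thus $\lambda E_1\cong\lambda'E_1'[t]$. There are triangles
\[
E_1\xrightarrow{\ \iota\ }\lambda E_1\to C,\qquad E_1'\xrightarrow{\ \iota'\ }\lambda'E_1'\to C' .
\]
The members of $U$ come before $E_1$ in the enumeration of $\hh$. So by (T1) the object $C$ is built from objects $F[-p]$ with $F\in U$ and $p\ge0$. The same holds for $C'$ and $U'$. Hence $\iota$ and $\iota'$ are injective on $\cH^0$, and their targets have no cohomology in negative degrees. It follows that $t=0$, and we identify the two targets.

The members of $U'$ are not in $I$, so they come after $E_1$. Thus $\Hom(E_1,C')=0$ by (T1), and $\iota$ factors through $\iota'$. Symmetrically $\iota'$ factors through $\iota$. Since both bundles are simple, we obtain $E_1\cong E_1'$ and $C\cong C'$. But every member of $U$ is incomparable in $\bar\hh$ with every member of $U'$, so $\Hom(C,C')=0$. Therefore $C=C'=0$, and Lemma \ref{chain}(1) gives
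\begin{equation}\label{orth}
\RHom(F,E_1)=0\quad\text{for all }F\in U\cup U'.
\end{equation}

We claim that $I\setminus U$ is a cut of $\hh$. If not, there is a relation $F\prec G$ as in \eqref{order} with $F\in U$ and $G\in I\setminus U$. As $J\cap J'$ is a cut of $\bar\hh$, we must have $G=E_1\otimes\omega^j$ with $j\ge1$. Then $F\otimes\omega^{-j}$ comes before $E_1$, so it lies in $J$. It does not lie in $J'$, because $F$ does not. So it belongs to $U$, and $\RHom(F,G)=0$ by \eqref{orth}. This is a contradiction.

Likewise $I'\setminus U'$ is a cut of $\hh'$. Both cuts are the set $(J\cap J')\cup\{E_1\otimes\omega^j\mid j\ge1\}$. So $\hh$ and $\hh'$ have a common window, and hence they coincide as ordered sets. Finally $\Phi\cong\lambda'^{-1}\lambda|_\A=\mu_{I',I}$.

\medskip

\emph{Injectivity.} It suffices to take $\Psi=g_*(-)\otimes L[s]\in\Aut\Db(X)$ with $\Psi_\sharp\cong\mathrm{id}$, and to show that $\Psi\cong\mathrm{id}$. Write $\pi_I$ for the composite of the mutations through $W(I)$, and put $K=I\cap\Psi(I)$. For every $M\in\Db(X)$ we have
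\begin{equation}\label{inj}
\mu_{K,\Psi(I)}\,\pi_{\Psi(I)}(\Psi M)\cong\mu_{K,I}\,\pi_I(M).
\end{equation}
Each side is obtained from $\Psi M$ or $M$ by a fixed finite sequence of mutations, to which Lemma \ref{chain}(1) applies.

First take $M=\omega^{-k}$ with $k\gg0$. Then $\RHom(F,M)$ lies in degree $n$ for all the bundles $F$ involved. By (T1) the mutations only add cohomology in degrees $\ge n-1$. So the lowest cohomology sheaf of the right side of \eqref{inj} is $M$, in degree $0$. In the same way that of the left side is $M\otimes L$, in degree $-s$. Hence $s=0$ and $L\cong\OO$.

Now take $M=\OO_x$. The right side of \eqref{inj} is the cone of a morphism to $\OO_x$ from a complex with locally free cohomology. So its cohomology is locally free away from $x$. Near $x$ it has a summand $\OO_x$ or the ideal sheaf of $x$, neither of which is free since $n\ge2$. The left side has the same property at $g(x)$. Hence $g=\mathrm{id}$.
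\end{proof}

\section{Autoequivalences of phantoms}

In all our examples the helix satisfies the stronger condition
\begin{equation}\label{top}
\Ext^q(E_a,E_b)=0\quad\text{for all $a<b$ and }q<n .
\end{equation}
By \eqref{duality}, the relations \eqref{order} then have a description which does not involve the enumeration: $E\prec F$ if $F\cong E\otimes\omega^{-1}$, or if $\Ext^n(E,F)\ne0$ and $F\not\cong E\otimes\omega$. So a standard equivalence respects two such helices as soon as it matches them as sets.

\begin{proof}[Proof of Theorem \ref{fake}]
1) The helix consists of all the bundles $\OO(j)$, and \eqref{top} is the Kodaira vanishing theorem. The functor $g_*(-)\otimes L$ preserves this set if and only if $L\cong\OO(j)$ for some $j$ and $g^*\OO(1)\cong\OO(1)$. So Theorem \ref{main} gives the stated group. Its second factor is generated by
\[
(-\otimes\OO(-1))_\sharp=\LL_\OO(-\otimes\OO(-1)),
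\]
whose $(n+1)$-st power is $\T=\Se^{-1}[n]$.

\medskip

2) By \cite[Theorem 1.2]{GKMS}, on these planes the collection is exceptional and $\OO(1)$ is the unique cube root of $\omega$. So all of $G_{21}$ preserves $\OO(1)$. The six planes form three complex conjugate pairs, and they are pairwise non-isomorphic \cite{KK,GKMS}. By Theorem \ref{main} their phantoms are pairwise inequivalent.

\medskip

3) The category $\A_S^G$ is the orthogonal to the bundles $\OO(-j)\otimes\chi$ on the stack $\mathcal X=[S/G]$. Here $j=0,1,2$, and $\chi$ runs over the group $\widehat G$ of characters. We use the following facts from \cite[Section 3 and Appendix]{GKMS}.
\begin{itemize}
\item The bundle $\OO(1)$ is $G_{21}$-linearized, compatibly with $\omega=\OO(3)$.
\item The group $G$ has three fixed points, and it acts faithfully on the fibre of $\omega$ at each of them.
\item The orbifold fundamental group $\overline\Gamma$ of $S/G_{21}$ is a maximal lattice in $PU(2,1)$.
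\end{itemize}
The helix consists of all the $\OO(j)\otimes\chi$, and it satisfies \eqref{top}.

We check that the description of $\Aut(\A)$ in Theorem \ref{main} holds on $\mathcal X$ for this collection. Serre duality and Serre vanishing hold on $\mathcal X$. The local arguments are carried out on invariant affine open subsets of $S$, and the point $x$ is taken in the free locus. Two steps need more care.

The first is that a non-zero coherent sheaf, twisted by $\omega^k$, has sections for all large $k$. On $\mathcal X$ this holds for all large $k$ in some residue class modulo $7$, because the stabilizers act faithfully on $\omega$. It was used in two places. One is the lower bound of Lemma \ref{degrees}(2). Under \eqref{top} this bound is not needed, since the ``remaining case'' in the proof of Proposition \ref{asymp} does not occur, and Step 2 of Proposition \ref{special} excludes $w(N)=-\infty$. The other is the non-vanishing of $H^w(X,\mathcal G_0)$. So Proposition \ref{asymp} takes the following form: the lowest degree of $\RHom(N,\T^kN)$ is at least $n-w(N)$ for $k\gg0$, with equality for infinitely many $k$. Thus $w$ is still invariant under equivalences, which is all that we used.

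The second is the theorem of Bondal and Orlov. It is replaced by a theorem of Kawamata \cite[Section 7]{Ka}: if a projective variety with quotient singularities has an ample canonical class which generates every local class group, then the autoequivalences of the derived category of the associated smooth stack are generated by shifts, line bundles and automorphisms. This applies to $S/G$.

It remains to compute the stabilizer. An automorphism of $S/G$ lifts to the ball and normalizes the orbifold fundamental group of $S/G$. The normalizer is a lattice containing $\overline\Gamma$, so it equals $\overline\Gamma$. Hence $\Aut(S/G)=G_{21}/G=\Z/3$. This group fixes $\OO(1)$ and acts faithfully on $\widehat G$. A line bundle preserves the helix exactly when it belongs to it. Therefore
\[
\Aut(\A_S^G)\cong\Z\times\Z\times(\widehat G\rtimes\Z/3)\cong\Z^2\times G_{21}.\qedhere
\]
\end{proof}

A fake projective plane may carry other exceptional triples of line bundles; see \cite{Fa}. Their phantoms can be compared in the same way.

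\begin{corollary}
Two exceptional triples of line bundles on fake projective planes $S$ and $S'$ have equivalent orthogonals if and only if some isomorphism $S\to S'$, followed by a twist by a line bundle, takes one helix to the other.
\end{corollary}

\begin{proof}
Normalize degrees so that $\deg\omega=3$. A line bundle of degree $d$ has Euler characteristic $(d-1)(d-2)/2$. So the degrees in an exceptional triple are $d,d-1,d-2$, and they decrease strictly along the helix. Kodaira vanishing gives \eqref{top}, and Theorem \ref{main} applies.
\end{proof}

We finish with an example which has moduli.

\begin{proposition}
Let $X$ be a Burniat surface with $K^2=6$. Let $\A$ be the $H$-phantom orthogonal to the collection $L_1,\dots,L_6=\OO$ of Alexeev and Orlov \cite{AO}. Then $\Aut(\A)\cong\Z^2\times H$, where $H$ is the group of automorphisms of $X$ which permute the $L_i$. The factor $\Z^2$ is generated by the shift and the Serre functor.
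\end{proposition}

\begin{proof}
We recall the following from \cite{AO}. There is a finite map $\pi\colon X\to Y$ onto the sextic del Pezzo surface. The map $\frac12\pi^*$ is an isometry from $\mathrm{Pic}(Y)$ onto $\mathrm{Pic}(X)$ modulo torsion, and it takes $-K_Y$ to $K$. The class on $Y$ corresponding to each $L_i$ has degree $0$ or $1$ on every $(-1)$-curve. The degrees $K\cdot L_i$ are $3,3,2,2,2,0$. Finally $\Hom(L_i,L_j)=\Ext^1(L_i,L_j)=0$ for $i\ne j$.

Let $D=L_i-L_j$ with $i\neq j$, and put $d=K\cdot D$. The class on $Y$ corresponding to $K+D$ is non-negative on all $(-1)$-curves, so $K+D$ is nef. Semi-orthogonality and Riemann--Roch give $D^2=|d|-2$. Since $|d|\le3$, we get $(K+D)^2=4+2d+|d|>0$. Thus $kK+D$ is nef and big for all $k\ge1$, and \eqref{top} follows from Kawamata--Viehweg vanishing.

The canonical degrees of the six orbits in the helix, taken modulo $6$, occur with multiplicities $2$, $3$ and $1$. These are distinct, so a functor $g_*(-)\otimes L$ which preserves the helix preserves the orbit of $\OO$. Hence $L$ is a power of $\omega$, and $g$ permutes the $L_i$. Now apply Theorem \ref{main}.
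\end{proof}

\end{document}
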